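\documentclass[letterpaper,reqno,11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainrestated}{Theorem \ref{th:main}}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BZ}{\mathbf{Z}}
\newcommand{\pts}{\mathcal P}
\newcommand{\curves}{\mathcal C}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{A short proof of the point-curve incidence bound\\ in the complex plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sheffer, Szab\'o, and Zahl showed that $m$ points and $n$ bounded-degree algebraic curves in $\CC^2$ with $k$ degrees of freedom have $O_\eps\big(m^{\frac{k}{2k-1}+\eps}n^{\frac{2k-2}{2k-1}}+m+n\big)$ incidences. We give a short proof that also removes the $\eps$, so the Pach--Sharir bound holds unchanged over $\CC$. The proof replaces polynomial partitioning with a linear change of coordinates that spreads out the Veronese images of the points. Apart from linear algebra, it uses only B\'ezout's theorem for two plane curves.
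\end{abstract}

\section{Introduction}
Given a finite set $\pts$ of points and a finite set $\curves$ of curves in a plane, we write $I(\pts,\curves)$ for the number of \emph{incidences}, that is, of pairs $(p,\gamma)\in\pts\times\curves$ with $p\in\gamma$. The model upper bound is due to Szemer\'edi and Trotter \cite{SzT}: for $m$ points and $n$ lines in $\RR^2$, this number is $O(m^{2/3}n^{2/3}+m+n)$.

Applications often call for curves other than lines. When the curves come from an algebraic problem, as in the work of Elekes and Szab\'o \cite{ES}, they are naturally defined over $\CC$. The classical proofs do not carry over directly, since they cut the plane into cells and a complex curve does not separate $\CC^2$.

\subsection{Previous work}
An arrangement $(\pts,\curves)$ is said to have $k$ \emph{degrees of freedom} and \emph{multiplicity type} $s$ when
\begin{itemize}
\item[(i)] no $k$ distinct points of $\pts$ lie together on more than $s$ curves of $\curves$, and
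\item[(ii)] no two curves of $\curves$ share more than $s$ points of $\pts$.
\end{itemize}

\begin{theorem}[Pach and Sharir \cite{PS92,PS}]\label{th:PS}
If $m$ points and $n$ algebraic curves of degree at most $D$ in $\RR^2$ form an arrangement with $k$ degrees of freedom and multiplicity type $s$, then they have $O_{k,s,D}\big(m^{\frac{k}{2k-1}}n^{\frac{2k-2}{2k-1}}+m+n\big)$ incidences.
\end{theorem}

In $\CC^2$, the case of lines is due to T\'oth \cite{Toth}. Solymosi and Tao \cite{ST} and Zahl \cite{Zahl} treated curves under additional hypotheses that include transversality, and Solymosi and de Zeeuw \cite{SdZ} treated point sets that are Cartesian products. The general case was obtained with a small loss in the exponent.

\begin{theorem}[Sheffer, Szab\'o, and Zahl \cite{SSZ}]\label{th:SSZ}
If $m$ points and $n$ algebraic curves of degree at most $D$ in $\CC^2$ form an arrangement with $k$ degrees of freedom and multiplicity type $s$, then for every $\eps>0$ they have $O_{\eps,k,s,D}\big(m^{\frac{k}{2k-1}+\eps}n^{\frac{2k-2}{2k-1}}+m+n\big)$ incidences.
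\end{theorem}

The proof in \cite{SSZ} is an induction based on Guth--Katz polynomial partitioning \cite{GK} in $\RR^4$. It needs a bound on the number of cells met by a real surface, degree bounds for singular loci, the Picard--Lindel\"of theorem to control the complex curves inside the partitioning hypersurface, and Theorem \ref{th:PS} itself. A related partitioning argument appears in \cite{Wang}.

Recently Lewko \cite{Lewko}, and independently Miao and Xie \cite{MX}, found algebraic proofs of Szemer\'edi--Trotter estimates that also work in positive characteristic; see also \cite{TwoPage,QH}. Makhul and Warren \cite{MW} deduced from Lewko's theorem a bound for irreducible curves of degree $D$ over any field. Its exponents are determined by $D$, and they do not improve when $k$ is small. We know of no derivation of Theorem \ref{th:SSZ} by these methods.

\subsection{New results}
We prove the following statement.

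\begin{theorem}\label{th:main}
Let $k,s,D$ be positive integers. Consider a set $\pts$ of $m$ points and a set $\curves$ of $n$ algebraic curves of degree at most $D$, both in $\CC^2$. If every $k$ distinct points of $\pts$ lie together on at most $s$ curves of $\curves$, then
\[
I(\pts,\curves)\le \big(2k+6^{k-1}\big)\,s^{\frac{1}{2k-1}}m^{\frac{k}{2k-1}}(Dn)^{\frac{2k-2}{2k-1}}+sm+2kDn .
\]
\end{theorem}

This contains Theorem \ref{th:SSZ}, with $\eps=0$ and without condition (ii). The curves may be reducible, singular, or tangent to each other. The proof stays in $\CC^2$, has no induction, and uses no earlier incidence theorem.

The idea is as follows. In $\RR^2$, a partitioning polynomial of degree $d$ produces cells with $O(m/d^2)$ points each, and a curve enters $O(d)$ of them. We replace the relation ``$p$ and $q$ share a cell'' with a weight $w(p,q)=|\langle u_p,u_q\rangle|^2$, where $u_p$ is a unit vector built from the values at $p$ of the monomials of degree less than $d$. In suitable coordinates, the weights at each point add up to $O(m/d^2)$. On the other hand, the vectors that come from one curve span only $O(d)$ dimensions, which forces large weights between the points of that curve.

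Several ingredients are borrowed. The change of coordinates is a rough form of the \emph{radial isotropic position} of Barthe \cite{Barthe} and Forster \cite{Forster}, which was applied to Sylvester--Gallai type problems in \cite{DSW,DH}. Rescaling and then comparing rank with trace is the method of Barak, Dvir, Wigderson, and Yehudayoff \cite{BDWY} for design matrices. The closest earlier argument is that of Dvir and Gopi \cite{DG}, who combined design matrices with the Veronese map to study rich lines in complex space. The outline of our count follows the partitioning proof of the real theorem, as in \cite{KMS}. To our knowledge, the use of the weights $w(p,q)$ in place of cells is new.

\section{Preliminaries}
\subsection{Curves and the Veronese map}
A \emph{curve of degree at most $D$} is the zero set $\BZ(f)\subset\CC^2$ of a non-constant polynomial $f\in\CC[x,y]$ with $\deg f\le D$. We use B\'ezout's theorem in the following form: if $g$ is irreducible and does not divide $f$, then $|\BZ(f)\cap\BZ(g)|\le\deg f\cdot\deg g$.

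For an integer $d\ge1$, let $V_d$ be the space of polynomials in $\CC[x,y]$ of degree less than $d$. Its dimension is $N=1+2+\dots+d$, so $d^2/2\le N\le d^2$. The \emph{Veronese map} is
\[
\nu\colon\CC^2\to\CC^N,\qquad \nu(x,y)=(x^iy^j)_{i+j<d}.
\]

\begin{lemma}\label{le:veronese}
Let $S\subset\CC^2$.
\begin{itemize}
\item[(a)] If $\nu(S)$ does not span $\CC^N$, then a non-zero polynomial of degree less than $d$ vanishes on $S$.
\item[(b)] If $S$ lies on a curve of degree at most $D$, then the span of $\nu(S)$ has dimension at most $Dd$.
\end{itemize}
\end{lemma}
\begin{proof}
Composition with $\nu$ identifies the linear functionals on $\CC^N$ with $V_d$. Hence
\[
\dim\operatorname{span}\nu(S)=N-\dim\{g\in V_d : g|_S=0\},
\]
which gives (a). Part (b) is clear when $d\le D$, since $N\le d^2$. Let $d>D$, and let $f$ define the curve. Every element of $fV_{d-D}\subset V_d$ vanishes on $S$, so the span has dimension at most $\dim V_d-\dim V_{d-D}=(d-D+1)+\dots+d\le Dd$.
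\end{proof}

\subsection{Gram matrices}
We give $\CC^N$ its standard Hermitian inner product and norm. The next inequality is well known; see for example \cite{Alon}.

\begin{lemma}\label{le:gram}
If unit vectors $u_1,\dots,u_\ell$ span a space of dimension at most $\rho$, then
\[
\ell^2\le\rho\sum_{i,j=1}^{\ell}|\langle u_i,u_j\rangle|^2 .
\]
\end{lemma}
\begin{proof}
The Hermitian matrix $G=(\langle u_i,u_j\rangle)_{i,j}$ has at most $\rho$ non-zero eigenvalues. Their sum is $\operatorname{tr}G=\ell$, and the sum of their squares is $\operatorname{tr}G^2=\sum_{i,j}|\langle u_i,u_j\rangle|^2$. Apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Spreading out a union of bases}
If unit vectors $u_p$ form $t$ orthonormal bases, then $\sum_p|\langle u_p,z\rangle|^2=t$ for every unit vector $z$. In this section we show that, after a change of coordinates, any $t$ bases satisfy nearly the same upper bound. The function $\Phi$ below is the usual potential for radial isotropic position. Since we can afford to lose a constant factor, we do not need it to attain its infimum.

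\begin{lemma}\label{le:spread}
Let $(v_p)_{p\in Q}$ be a family of vectors that can be partitioned into $t\ge1$ bases of $\CC^N$. Then there is an invertible matrix $A$ such that the unit vectors $u_p=Av_p/\|Av_p\|$ satisfy
\[
\sum_{p\in Q}|\langle u_p,z\rangle|^2\le 3t\qquad\text{for every unit vector }z\in\CC^N .
\]
\end{lemma}
\begin{proof}
For an invertible $N\times N$ matrix $A$, put
\[
\Phi(A)=|\det A|^{-2t}\prod_{p\in Q}\|Av_p\|^2 .
\]
By Hadamard's inequality, a determinant is at most the product of the lengths of its columns in absolute value. Thus each of the $t$ bases $(v_p)_{p\in B}$ satisfies
\[
\prod_{p\in B}\|Av_p\|\ge|\det A|\cdot\big|\det(v_p)_{p\in B}\big| .
\]
Multiplying these inequalities shows that $\inf\Phi>0$. Fix $A$ with $\Phi(A)\le2\inf\Phi$.

Given a unit vector $z$, let $T$ be the linear map that sends $z$ to $z/2$ and is the identity on $z^\perp$. Then $\det T=1/2$ and $\|Tu_p\|^2=1-\frac34|\langle u_p,z\rangle|^2$. By the choice of $A$,
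\[
\frac12\le\frac{\Phi(TA)}{\Phi(A)}=4^t\prod_{p\in Q}\Big(1-\frac34|\langle u_p,z\rangle|^2\Big)\le4^t\exp\Big(-\frac34\sum_{p\in Q}|\langle u_p,z\rangle|^2\Big).
\]
Taking logarithms, the sum is at most $\frac43(2t+1)\ln2\le4t\ln2<3t$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}
We recall the statement.

\begin{mainrestated}
Let $k,s,D$ be positive integers. Consider a set $\pts$ of $m$ points and a set $\curves$ of $n$ algebraic curves of degree at most $D$, both in $\CC^2$. If every $k$ distinct points of $\pts$ lie together on at most $s$ curves of $\curves$, then
\[
I(\pts,\curves)\le \big(2k+6^{k-1}\big)\,s^{\frac{1}{2k-1}}m^{\frac{k}{2k-1}}(Dn)^{\frac{2k-2}{2k-1}}+sm+2kDn .
\]
\end{mainrestated}

\begin{proof}
We may assume that $m,n\ge1$. Let $d\ge1$ be an integer, to be chosen at the end, and let $\nu\colon\CC^2\to\CC^N$ be the corresponding Veronese map.

\paragraph{Splitting the point set.}
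For as long as possible, remove from $\pts$ a set of $N$ points whose images under $\nu$ form a basis of $\CC^N$. The number $t$ of sets removed satisfies $t\le m/N\le2m/d^2$. Let $\pts_1$ be their union and let $\pts_0=\pts\setminus\pts_1$. By construction, $\nu(\pts_0)$ does not span $\CC^N$.

\paragraph{Incidences with the bases.}
We claim that
\begin{equation}\label{eq:bases}
I(\pts_1,\curves)\le kDdn+sm\,(6m/d^2)^{k-1}.
\end{equation}
This is trivial if $t=0$. Otherwise, apply Lemma \ref{le:spread} to $(\nu(p))_{p\in\pts_1}$ to obtain unit vectors $u_p$, and set $w(p,q)=|\langle u_p,u_q\rangle|^2\in[0,1]$. Taking $z=u_p$ in that lemma gives
\begin{equation}\label{eq:total}
\sum_{q\in\pts_1}w(p,q)\le 3t\le 6m/d^2\qquad\text{for every }p\in\pts_1 .
\end{equation}
Call an incidence $(p,\gamma)\in\pts_1\times\curves$ \emph{light} if $\sum_{q\in\pts_1\cap\gamma}w(p,q)<k$, and \emph{heavy} otherwise.

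Fix a curve $\gamma$, and let $L$ be the set of points that form a light incidence with it. The vectors $u_p$ arise from the vectors $\nu(p)$ by one linear map followed by rescaling. By Lemma \ref{le:veronese}(b), those with $p\in L$ therefore span at most $Dd$ dimensions. Lemma \ref{le:gram} gives
\[
|L|^2\le Dd\sum_{p\in L}\sum_{q\in L}w(p,q)\le Dd\cdot k|L| .
\]
Thus $|L|\le kDd$, and there are at most $kDdn$ light incidences in all.

Now fix a point $p\in\pts_1$. For a heavy incidence $(p,\gamma)$, consider
\[
W_\gamma=\sum w(p,q_1)\cdots w(p,q_{k-1}),
\]
where the sum is over all tuples $(q_1,\dots,q_{k-1})$ of distinct points of $(\pts_1\cap\gamma)\setminus\{p\}$. (When $k=1$, the only tuple is the empty one and $W_\gamma=1$.) Each weight is at most $1$, so after any $k-1$ or fewer points are deleted from $\pts_1\cap\gamma$, the remaining weights $w(p,q)$ still add up to at least $1$. Summing over $q_{k-1}$, then over $q_{k-2}$, and so on, we find that $W_\gamma\ge1$. A given tuple occurs for at most $s$ curves $\gamma$, since each of them contains the $k$ distinct points $p,q_1,\dots,q_{k-1}$. By \eqref{eq:total}, the number of heavy incidences at $p$ is therefore at most
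\[
\sum_{\gamma\,:\,(p,\gamma)\text{ heavy}}W_\gamma\le s\Big(\sum_{q\in\pts_1}w(p,q)\Big)^{k-1}\le s\,(6m/d^2)^{k-1}.
\]
Summing over $p$ and adding the light incidences proves \eqref{eq:bases}.

\paragraph{Incidences with the remaining points.}
By Lemma \ref{le:veronese}(a), a non-zero polynomial of degree less than $d$ vanishes on $\pts_0$. Let $g_1,\dots,g_r$ be its irreducible factors, and partition $\pts_0$ into sets $S_i\subset\BZ(g_i)$. (If the polynomial is constant, then $\pts_0$ is empty and $r=0$.)

Suppose that a curve of $\curves$ contains more than $kD\deg g_i$ points of $S_i$. Then $|S_i|\ge k$, and by B\'ezout's theorem the curve contains $\BZ(g_i)$, hence all of $S_i$. So there are at most $s$ such curves, and $I(S_i,\curves)\le kDn\deg g_i+s|S_i|$. Summing over $i$ gives
\begin{equation}\label{eq:rest}
I(\pts_0,\curves)\le kDdn+sm .
\end{equation}

\paragraph{Choosing the degree.}
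Adding \eqref{eq:bases} and \eqref{eq:rest}, we obtain for every integer $d\ge1$
\[
I(\pts,\curves)\le 2kDdn+6^{k-1}\frac{sm^k}{d^{2k-2}}+sm .
\]
Take $d=\lceil\lambda\rceil$, where $\lambda=\big(sm^k/(Dn)\big)^{\frac1{2k-1}}$. The theorem follows, since $\lambda\le d\le\lambda+1$ and
\[
Dn\lambda=\frac{sm^k}{\lambda^{2k-2}}=s^{\frac{1}{2k-1}}m^{\frac{k}{2k-1}}(Dn)^{\frac{2k-2}{2k-1}} .\qedhere
\]
\end{proof}

\end{document}
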